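\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cI}{\mathcal I}
\newcommand{\cB}{\mathcal B}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\Var}{Var}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Almost conservation down to the scaling exponent]
{Almost conservation down to the scaling exponent for non-integrable
Schr\"odinger equations with derivative}
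\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $iu_t+u_{xx}+i|u|^2u_x+b|u|^4u=0$ on the line, for any real $b$.
We prove that for every $s>0$ the $H^s$ norm of a solution is controlled by
that of its data and grows more slowly than any power of time. As a consequence
there are global solutions in $C(\R;H^s)$ for every $s>0$, that is, in the whole
scaling-subcritical range. The mass is assumed to lie below the threshold of
the $H^1$ theory, and is arbitrary in the defocusing case. Complete
integrability is not used. The proof rests on almost conservation laws whose
frequency cutoffs move with the solution so as to avoid its solitary waves.
\end{abstract}

\maketitle

\section{Introduction}

Our aim is to carry the method of almost conservation laws down to the scaling
exponent for the initial value problem
\begin{equation}\label{ivp}
\left\{\begin{array}{l}
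iu_t+u_{xx}+i|u|^2u_x+b|u|^4u=0,\\
u(0,x)=u_0(x),\qquad x\in\R,\ t\in\R,
\end{array}\right.
\end{equation}
where $b\in\R$. When $b=0$ this is a gauge-equivalent form of the derivative
nonlinear Schr\"odinger equation of plasma physics, which is completely
integrable. When $b\ne0$ it fails the Painlev\'e test \cite{CC}. The symmetry
$u\mapsto\ell^{1/2}u(\ell^2t,\ell x)$ makes $L^2$ the critical space.

Put $\beta=1+\frac{16}3b$. The flow conserves the mass $\|u\|_2^2$, and the
momentum and energy
$$P(u)=\Im\int\bar uu_x\,dx,\qquad
E(u)=\int\Big|u_x+\frac i4|u|^2u\Big|^2-\frac\beta{16}|u|^6\,dx.$$
These control the $H^1$ norm when the mass is less than
\begin{equation}\label{thr}
M^*(b):=\sup_{|k|\le1}\ 2\int_0^\infty
\Big(1-k^2-\frac k2r-\frac\beta{16}r^2\Big)_+^{1/2}dr .
\end{equation}
This is the threshold of Wu \cite{Wu} and M.~Hayashi \cite{Ha}. One has
$M^*(0)=4\pi$, and $M^*(b)=\infty$ in the defocusing range $b\le-\frac3{16}$.
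Below the threshold, data in $H^\infty=\bigcap_kH^k$ have global $H^\infty$
solutions. Our main result is the following.

\begin{theorem}\label{main}
Let $b\in\R$, $M<M^*(b)$, $s>0$ and $\epsilon>0$. There is
$C=C(b,M,s,\epsilon)$ such that every $H^\infty$ solution of \eqref{ivp} with
$\|u_0\|_2^2\le M$ satisfies
\begin{equation}\label{bound}
\|u(t)\|_{\dot H^s}\le C\|u_0\|_{\dot H^s}
\big(1+|t|\,\|u_0\|_{\dot H^s}^{2/s}\big)^\epsilon
\qquad\text{for all }t\in\R.
\end{equation}
\end{theorem}

The proof also gives compactness, and hence global solutions at every
subcritical regularity. Write $\mathcal F(u)=i|u|^2u_x+b|u|^4u$, and let
$S_\lambda$ be a smooth projection to frequencies $|\xi|\lesssim\lambda$.

\begin{theorem}\label{exist}
Let $s>0$, and let $u_0\in H^s$ satisfy $\|u_0\|_2^2<M^*(b)$. If
$u_0^n\in H^\infty$ converge to $u_0$ in $H^s$, then a subsequence of the
corresponding solutions converges in $C([-T,T];H^s)$ for every $T$. The limit
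$u\in C(\R;H^s)$ conserves mass and obeys \eqref{bound}. It solves \eqref{ivp}
in the sense that
$$i\int(u(t)-u_0)\phi+\int_0^t\!\!\int u\phi_{xx}
+\lim_{j\to\infty}\int_0^t\!\!\int\mathcal F(S_{2^j}u)\phi=0$$
for all $t$ and all $\phi$ with $\hat\phi\in C_c^\infty(\R)$.
\end{theorem}

We recall what was known, starting with $b=0$. The $H^1$ theory is due to
N.~Hayashi and Ozawa \cite{HO,Oz}. Takaoka \cite{Ta} proved local
well-posedness for $s\ge\frac12$, and below this exponent the flow is not
uniformly continuous \cite{BL}. Colliander, Keel, Staffilani, Takaoka and Tao
\cite{CKSTT1,CKSTT2} used almost conserved energies to prove global
well-posedness for $s>\frac12$ and mass below $2\pi$. They stressed that their
argument makes no use of integrability and covers the defocusing equations
\eqref{ivp} as well. The exponent $s=\frac12$ was reached in \cite{MWX}, and
the mass was raised to $4\pi$ in \cite{Wu,GW}. Later progress has come from the
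Lax pair. It gives a priori bounds for $s>0$ \cite{KS,KNV}, the large data
theorem of Bahouri and Perelman \cite{BP}, and the global well-posedness in
$L^2$ proved by Harrop-Griffiths, Killip, Ntekoume and Vi\c san \cite{HKNV}.
Thus our theorems are of interest for $b\ne0$.

Without integrability, the lowest regularity at which we know of a priori
bounds for equations of this type is $s>\frac14$. These bounds are local in
time and are due to Guo \cite{Gu}, who used the short-time method of
\cite{CCT,KT}. The notion of solution in Theorem \ref{exist} is modelled on
\cite{CCT}. For $s>1$ the standard methods \cite{Bo,St} lead to polynomial
bounds in time, so Theorem \ref{main} appears to be new for smooth norms too.

The obstacle is the presence of small solitary waves. Near a frequency $\xi$,
equation \eqref{ivp} behaves like a cubic Schr\"odinger equation with coupling
constant $\xi$. It is therefore focusing on one half of the frequency axis,
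whatever the value of $b$. A wave of mass $m=|\xi|^{-2s}$ need not disperse,
and after rescaling we must follow it for a time $|\xi|^2=m^{-1/s}$. The
general theory of Ifrim and Tataru for one-dimensional cubic flows gives global
bounds in the defocusing case \cite{IT1,IMT}. In the focusing case it reaches
the time $m^{-4}$ \cite{IT2}, which corresponds again to $s=\frac14$. To treat
all $s>0$ we must go beyond every power of $m^{-1}$. But a fixed Fourier
multiplier may cut through a non-dispersing wave, and then produces an error at
a constant rate for all time.

We let the cutoff depend on the solution. Consider the convex function
$$G_t(\xi)=\int(\zeta-\xi)_+|\hat u(t,\zeta)|^2\,d\zeta$$
and lower a parabola onto its graph. Since $G_t''=|\hat u|^2$, there is little
mass near the point of contact, at every scale. So no solitary wave lives
there. A wave on either side of that point contributes to $G_t$ only through
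its mass and momentum, which its self-interaction conserves. It follows that
the contact points are moved only by interactions between waves of different
speeds. We show that such interactions bound the \emph{total variation in time}
of a typical contact point. Cutting the solution at these moving points gives
pieces which almost satisfy the local conservation of mass. An interaction
Morawetz identity for the pieces then bounds the interactions we started from,
with a gain of a power of the frequency. Iterating this gain beats any
polynomial in time. Finally, the energy of the piece between a negative and a
positive contact point serves as the almost conserved energy.

Several ingredients are borrowed. Correcting a quadratic quantity by a quartic
term is the idea of \cite{CKSTT2}. Bilinear estimates from interaction
identities go back to \cite{CKSTT3,PV}, and we use them in the density--flux
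form of \cite{IT1}. Removing a polynomial loss by an iterated gain is the
mechanism of Dodson's long-time Strichartz estimates \cite{Do}, and of the
long-time bilinear estimates of Su and Zhao \cite{SZ} for the defocusing cubic
equation on $\R^3$. Sliding parabolas are familiar from elliptic regularity
theory \cite{Sa}. We have not seen them used to choose frequency cutoffs.

We do not prove uniqueness for $s<\frac12$. Nor do we reach $s=0$ or
$\epsilon=0$.

\begin{remark}
The family considered in \cite{CKSTT2} is, up to time reversal,
$$iu_t+u_{xx}+ia_1|u|^2u_x+ia_2u^2\bar u_x+a_3|u|^4u=0,\qquad a_j\in\R.$$
Multiplication by $\exp(ic\int_{-\infty}^x|u|^2)$ shifts $a_1$ and $a_2$ by the
same amount. If $a_1=a_2$ one arrives at the quintic equation without
derivative. Otherwise, after a reflection and a change of amplitude, one
arrives at \eqref{ivp}. So \eqref{ivp} is the normal form of every member of
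the family whose derivative term cannot be removed.
\end{remark}

\section{Notation and Known Facts}

The Fourier transform is unitary, $\|\cdot\|_p$ is the $L^p(\R)$ norm, and
$\tau_hf=f(\cdot-h)$. Fix a smooth even function $0\le\chi\le1$, equal to $1$
on $[-1,1]$ and supported in $[-2,2]$. The multiplier $S_r$ has symbol
$\chi(\xi/r)$. For even $n$ we write
$$\Lambda_n(M_n)=c_n\int_{\xi_1-\xi_2+\dots-\xi_n=0}M_n(\xi_1,\dots,\xi_n)\,
\hat z(\xi_1)\overline{\hat z(\xi_2)}\cdots\overline{\hat z(\xi_n)},$$
normalized so that $\Lambda_n(1)=\int|z|^n$. The \emph{spread} of a tuple of
frequencies is $\max|\xi_j-\xi_k|$, and $\bar\xi$ denotes its mean.

The only result we quote is the classical local theory \cite{HO,Oz}: data in
$H^\infty$ give a unique solution of \eqref{ivp} in $C_tH^\infty$, which
conserves mass, $P$ and $E$, and which continues as long as its $H^1$ norm is
bounded. We include a short proof of the coercivity behind \cite{Wu,Ha}.

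\begin{lemma}\label{coercive}
If $f\in H^1$ and $\|f\|_2^2\le M<M^*(b)$, then
$\|f_x\|_2^2\le C_{b,M}(|E(f)|+P(f)^2)$.
\end{lemma}

\begin{proof}
Let $\rho=|f|^2$ and $\phi=f\exp(\frac i4\int_{-\infty}^x\rho)$. Then
$E=\|\phi_x\|_2^2-\frac\beta{16}\int\rho^3$, and
$\|f_x\|_2\le C_M\|\phi_x\|_2$ by the Gagliardo--Nirenberg inequality. This
settles the case $\beta\le0$. If $\beta>0$, let $k$ attain the supremum in
\eqref{thr}. Let $U(r)$ be the quadratic polynomial there, let $r_0$ be its
positive root, and put $\ell=\|\rho\|_\infty/r_0$. Then
\begin{align*}
E+2\ell kP+\ell^2\|f\|_2^2
&=\int|\phi_x+i\ell k\phi|^2+\ell^2\rho\,U(\rho/\ell)\\
&\ge\ell\int|\rho_x|\,U(\rho/\ell)^{1/2}\ \ge\ \ell^2M^*(b).
\end{align*}
Hence $\|\rho\|_\infty^2\le C(|E|+P^2)$, which bounds $\int\rho^3$ and then
$\|\phi_x\|_2^2$.
\end{proof}

The next fact lets us estimate every interaction by bilinear norms.

\begin{lemma}\label{pairs}
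Let $n\in\{4,6,8,10\}$. Suppose that $\xi_1,\dots,\xi_n$ have spread at least
$10r>0$ and that $|\xi_1-\xi_2+\dots-\xi_n|\le r$. Then there are two disjoint
pairs $\{j,k\}$ with $|\xi_j-\xi_k|\ge r$.
\end{lemma}

\begin{proof}
Otherwise the pairs at distance at least $r$ form a triangle or a star. In the
first case some frequency is within $r$ of all the others, so the spread is at
most $2r$. In the second, all frequencies but one are within $r$ of each other.
The constraint then puts the last within $5r$ of one of them, so the spread is
at most $6r$.
\end{proof}

\begin{definition}\label{packet}
A \emph{packet} on a bounded time interval is a function $v(t)\in L^2$, of
class $C^1$ in $t$ apart from finitely many jumps, with two properties. Its
Fourier support lies in a fixed bounded interval, called its \emph{band}.
Between the jumps,
\begin{gather*}
\partial_t|v|^2+2\partial_x\Im(\bar vv_x)=f_0+\partial_x(f_1+f_2),\\
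|f_1|\le\pi*(|v|g),\qquad|f_2|\le C\|v(t)\|_\infty^2|v|^2,
\end{gather*}
where $g\ge0$, $\pi$ is a probability measure independent of $t$, and $C$ is an
absolute constant. The \emph{mass} of $v$ is $\sup_t\|v(t)\|_2^2$. Its
\emph{cost} is
$$\|f_0\|_{L^1_{t,x}}+\|g\|_{L^2_{t,x}}^2+\sum_{\text{jumps}}\sup_y
\Big|\int\sgn(x-y)\big(|v(t+)|^2-|v(t-)|^2\big)dx\Big|.$$
\end{definition}

Mass and cost are invariant under the scaling of \eqref{ivp}. The total
variation of $\|v(t)\|_2^2$ is at most the cost. We write
$$\cB(f,g)=\sup_h\|f\,\tau_hg\|_{L^2_{t,x}}^2 .$$

\begin{lemma}\label{bilinear}
Let $v_1,v_2$ be packets with masses $m_j$ and costs $\nu_j$. Suppose that
their bands have length $O(\ell)$ and are at distance at least $\ell$, and that
$\|v_j\|_{L^\infty_{t,x}}^2\le c\ell$ for a small absolute constant $c$. Then
$$\ell\,\cB(v_1,v_2)\lesssim m_1m_2+m_1\nu_2+m_2\nu_1.$$
\end{lemma}

\begin{proof}
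Let the band of $v_1$ be the one on the right. Put $w=\tau_hv_2$ and
$$Q=\iint\sgn(x-y)|v_1(x)|^2|w(y)|^2\,dx\,dy,\qquad |Q|\le m_1m_2.$$
The linear fluxes contribute
$$4\Im\int\overline{v_1\bar w}\;\partial_x(v_1\bar w)\ge4\ell\|v_1w\|_2^2$$
to $dQ/dt$, because $v_1\bar w$ has frequencies in $[\ell,\infty)$. Integrate
in time, and write $\cB=\cB(v_1,v_2)$, which is finite. The terms $f_0$ and the
jumps contribute at most $m_1\nu_2+m_2\nu_1$. The terms $f_2$ contribute
$O(c\ell\cB)$. The term $f_1$ of $v_1$ contributes at most
$$2\|w\|_{L^\infty_{t,x}}\cB^{1/2}\nu_1^{1/2}
\lesssim(\ell\cB)^{1/2}(m_2\nu_1)^{1/2}$$
by Bernstein's inequality, and symmetrically for $v_2$. Take the supremum in
$h$ and absorb.
\end{proof}

\section{The Gauge Transformation and the Moving Cutoffs}

We first reduce Theorem \ref{main} to a bootstrap statement. Put
$C_0=50(1+s^2)$.

\begin{proposition}\label{global}
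Let $M<M^*(b)$, let $K\ge C_0$ be an integer, and let $N\ge N_0(b,M,s,K)$ be
dyadic. Let $u$ be an $H^\infty$ solution on $[0,T]$, where $T\le N^K$, with
$$\|u_0\|_2^2\le M,\qquad\|u_0\|_{\dot H^s}\le N^{-C_0},\qquad
\sup_{[0,T]}\|u(t)\|_{\dot H^s}\le1.$$
Then $\sup_{[0,T]}\|u(t)\|_{\dot H^s}\le\frac12$.
\end{proposition}

To deduce the theorem, choose $K$ with $K-2C_0/s\ge C_0/\epsilon$. Given $t>0$
and $u_0\neq0$, let $N\ge N_0$ be the least dyadic number with
$N^{K-2C_0/s}\ge t\|u_0\|_{\dot H^s}^{2/s}$. Rescale so that
$\|u_0\|_{\dot H^s}=N^{-C_0}$. The time $t$ becomes at most $N^K$. By
continuity the norm has grown at most by the factor $N^{C_0}$, which is
\eqref{bound}. For $t<0$ use the symmetry $u\mapsto\bar u(-t,-x)$.

From now on $\sigma=\min(s,\frac14)$, $N$ is large, and $u$ is an $H^\infty$
solution on $[0,T]$ such that
\begin{equation}\label{hyp}
T\le N^K,\qquad\|u\|_2^2\le M,\qquad
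\int_{|\xi|\ge r}|\hat u(t,\xi)|^2d\xi\le r^{-2\sigma}\quad(r\ge1).
\end{equation}
Implicit constants may depend on $b,M,s,K$. Fix a dyadic $\lambda\ge N$ and set
$$\alpha=\lambda^{-\sigma},\qquad\kappa=\alpha^{1/K},\qquad
\delta=\lambda^{-2K-4},\qquad L=\log\lambda.$$
We write $X\lessapprox Y$ for $X\lesssim L^CY$. \emph{Until the end of Section
\ref{barriers} we rescale $u$ so that the frequency $\lambda$ becomes $1$.} The
time interval then has length at most $\lambda^{K+2}$.

\subsection*{The gauge}
We apply the gauge transformation of \cite{HO} to the low frequencies of the
density only. Let $S=S_\kappa$ and
$$\theta[f]=\frac12\int_{-\infty}^xS|f|^2,\qquad\theta=\theta[u],\qquad
z=e^{i\theta}u.$$
The density $\rho=|u|^2=|z|^2$ obeys
$\rho_t+\partial_x(2\Im(\bar uu_x)+\frac12\rho^2)=0$. A computation gives
$iz_t+z_{xx}=\cN(z)$, where
\begin{equation}\label{gauged}
\begin{split}
\cN(z)={}&-i\big((1-S)\rho\big)z_x+i\,S(z\bar z_x)\,z\\
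&-\Big(S\big(\tfrac12\rho S\rho-\tfrac14\rho^2\big)-\tfrac14(S\rho)^2
+\tfrac12\rho S\rho+b\rho^2\Big)z.
\end{split}
\end{equation}
For any $v\in H^\infty$ we have
\begin{equation}\label{localmass}
2\Im\big(\bar v\,\cN(v)\big)=\partial_x\big(|v|^2S|v|^2-\tfrac12|v|^4\big).
\end{equation}
The gauged equation conserves the mass and the functionals
$$\cP(v)=P(e^{-i\theta[v]}v)=\Im\int\bar vv_x-\frac12\int|v|^2S|v|^2,\qquad
\cE(v)=E(e^{-i\theta[v]}v).$$
The second is a polynomial of degree six. By local existence, the derivatives
of these functionals in the direction $iv_{xx}-i\cN(v)$ vanish at every
$v\in H^\infty$.

Since $\|\partial_x^k\theta\|_\infty\lesssim_k\kappa^k$, we have
$\|(1-S_r)e^{\pm i\theta}\|_\infty\lesssim_k(\kappa/r)^k$ for $r\ge\kappa$.
Suppose that $\varphi,\tilde\varphi$ are bounded symbols and that
$\tilde\varphi=1$ within distance $r\gtrsim1$ of the support of $\varphi$. It
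follows that for $\|f\|_2\lesssim1$ and every $k$,
\begin{equation}\label{convert}
\varphi(D)\big(e^{\pm i\theta}f\big)
=\varphi(D)\big(e^{\pm i\theta}\tilde\varphi(D)f\big)
+O_{L^2}\big((\lambda r)^{-k}\big).
\end{equation}
We call such errors \emph{negligible}. With $k_r(x)=r(1+r|x|)^{-2}$ we also
have
\begin{equation}\label{small}
\int_{|\xi|\ge1/8}|\hat z|^2\lesssim\alpha^2,\qquad
\|\theta_x\|_\infty\lesssim\alpha\kappa,\qquad
\big\|k_r*|z|\big\|_\infty^2\lesssim\alpha r\quad(r\gtrsim1).
\end{equation}
The first bound follows from \eqref{hyp} and \eqref{convert}. For the others,
split $u$ at frequency $\lambda^{-1/2}$. The low part has squared supremum
$O(\lambda^{-1/2})=O(\alpha\kappa)$, and the high part has mass at most
$\alpha$.

\subsection*{Interactions}
Put $A=10^5$, $C_1=200A$ and $n_0=\lceil(2K+3)/\sigma\rceil$. Fix a dyadic
constant $d_0$ with $C_1d_0\le1/(200n_0)$. The letters $d,e$ denote dyadic
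numbers. For a tuple of frequencies let
$$\chi_d=\prod_{j<k}\chi\Big(\frac{\xi_j-\xi_k}{Ad}\Big),\qquad
\psi_d=\chi_{2d}-\chi_d\quad(d\ge\delta),\qquad\psi_{\delta/2}=\chi_\delta.$$
Then $\sum_{d\ge\delta/2}\psi_d=1$. On the support of $\psi_d$ the spread is at
most $4Ad$, and it is at least $Ad$ if $d\ge\delta$.

Let $\cI_d$ be the set of \emph{windows} $[kd,(k+1)d)$, $k\in\mathbb Z$. Let
$(\varphi_I)_{I\in\cI_d}$ be a partition of unity, smooth at scale $d$, with
$\varphi_I$ supported in the concentric triple of $I$. Write
$z_I=\varphi_I(D)z$. Two windows are \emph{separated} if their centres are at
least $100d$ apart.

Let $\frac14\le|\xi|\le4$. If $d<d_0$, a window of $\cI_d$ is \emph{near} $\xi$
if it is within $C_1d$ of the window containing $\xi$. If $d\ge d_0$, it is
near $\xi$ if it is within $C_1d+4$ of the origin. Let
$\omega_d=\sum_{\delta/2\le e\le1+d}k_e$, and let $\pi_d$ be the average of the
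convolution powers of $\omega_d/\|\omega_d\|_1$ of orders $0,\dots,100$. At
each time define
$$X_d(\xi)=\sum_{\substack{I,J\in\cI_d\text{ near }\xi\\ \text{separated}}}
\int\|z_I\,\tau_hz_J\|_2^2\,d\pi_d(h).$$
Define $Y_d$ in the same way with $z$ replaced by
$z^\sharp=(1-S_{\kappa/10})z$, and put
$$D_d(\xi)=\begin{cases}X_d(\xi),&\delta\le d<d_0,\\
d^{1+\sigma}\big(\kappa X_d+\kappa^{-1}Y_d\big),&d\ge d_0.\end{cases}$$
For $d<d_0$ this is constant on each window $I$, and we also write $D_d(I)$.
For $d\ge d_0$ it does not depend on $\xi$.

\subsection*{Barriers}
Let $\mu_t$ be the measure $|\hat z(t,\xi)|^2d\xi$ restricted to
$\frac18\le|\xi|\le8$. Set
$$m=\sup_t\mu_t(\R)\lesssim\alpha^2,\qquad
\mu_t^*(\xi,r)=\sup_{r'\ge r}\frac{\mu_t([\xi-r',\xi+r'])}{r'}.$$

\begin{definition}
A \emph{barrier} on a time interval is a step function $\gamma$ with values in
$[\frac38,3]$, or in $[-3,-\frac38]$, such that
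$\mu_t^*(\gamma(t\pm),\delta)\le\alpha L^{2n_0+2}$ for all $t$. Its cost is
$$\cost(\gamma)=\alpha\Var\gamma
+\int\Big(\delta+\sum_{d\ge\delta}D_d(\gamma(t))\Big)dt.$$
\end{definition}

Fix a smooth nondecreasing function $\Pi$, equal to $0$ on $(-\infty,-1]$ and
to $1$ on $[1,\infty)$. We write $\Pi_\xi$ both for the function
$\Pi((\cdot-\xi)/\delta)$ and for the corresponding multiplier. Here is the
first almost conservation law.

\begin{lemma}\label{cut}
Let $\gamma,\gamma'$ be barriers with $\sup\gamma<\inf\gamma'$, and let $\nu$
be the sum of their costs. Then $v=(\Pi_\gamma-\Pi_{\gamma'})z$ is a packet,
and $\|v\|_\infty^2\lessapprox\alpha$. If $\gamma,\gamma'$ have the same sign,
the cost of $v$ is $\lessapprox\nu$. If they have opposite signs, the cost of
$v$ and the total variations of $\cP(v)$ and $\cE(v)$ are
$\lessapprox\alpha^{-1}\nu$.
\end{lemma}

To find barriers we need a second law. For a smooth real weight $g$ let
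$$\cA(g)=\int g|\hat z|^2-\frac12\sum_{\delta/2\le e\le8d_0}
\Lambda_4\Big(\chi\Big(\frac{\xi_1-\xi_2}\kappa\Big)\,\psi_e\,
(g'*\phi_e)(\bar\xi)\Big).$$
Here $\phi_e=e^{-1}\phi_1(\cdot/e)$, and $\phi_1$ is a smooth probability
density on $[-1,1]$. The quartic term is real. It is a localized version of the
quartic term of $\cP$. The \emph{corrected tail mass} is
$$H_t(\xi)=\cA(\Pi_\xi)\quad(\tfrac14\le\xi\le4),\qquad
H_t(\xi)=\cA(\Pi_\xi-1)\quad(-4\le\xi\le-\tfrac14).$$

\begin{lemma}\label{ramp}
If $\xi<\xi'$ both lie in $[\frac14,4]$, or both in $[-4,-\frac14]$, then
$$\Big|\frac d{dt}\int_\xi^{\xi'}H_t(\zeta)\,d\zeta\Big|\lessapprox
\delta(\xi'-\xi)+\sum_{d\ge\delta}\min(d,\xi'-\xi)
\big(D_d(\xi)+D_d(\xi')\big).$$
\end{lemma}

The point is that only interactions near the two endpoints appear on the right.
We prove these lemmas in the next section. In Section \ref{barriers} we deduce
the main step of the argument.

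\begin{proposition}\label{cheap}
Let $\Phi=\lambda^{-K-1}+\sum_{d\ge d_0}\int D_d\,dt$. Every interval of length
$\gtrsim1$ in $\{\frac12\le|\xi|\le2\}$ contains the range of a barrier,
defined on the whole time interval, whose cost is $\lessapprox\alpha m+\Phi$.
\end{proposition}

\section{Multilinear Estimates and Proofs of Lemmas \ref{cut} and \ref{ramp}}

The expressions to be estimated are formed from at most ten factors $z_I$ or
$\overline{z_I}$, with $I\in\cI_d$ near a point $\xi$, by taking products and
applying a bounded number of the following operators:
\begin{itemize}
\item $S$, $S_{\kappa/10}$ and $S_d$;
\item $\Pi_\zeta$ and $(1+d)^{-1}\partial_x$, on functions of frequency
$O(1+d)$;
\item $\kappa^{-1}\partial_x$, on functions of frequency $O(\kappa)$;
\item multilinear multipliers which are bump functions adapted to a cube of
side $\sim e$, where $\delta/2\le e\lesssim1+d$.
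\end{itemize}
The linear ones have kernels $O(\omega_d)$, uniformly in $\zeta$. The
multilinear ones have kernels $O(\prod_j\omega_d(h_j))$. Such an expression is
therefore bounded pointwise by a superposition of products
$\prod|\tau_{h_j}z_{I_j}|$, in which the distribution of each difference
$h_j-h_k$ is at most $\log^C(\lambda(1+d))\,\pi_d$. The factor $d^\sigma$ in
$D_d$ absorbs the logarithms of $d$. Up to these logarithms, H\"older's
inequality gives two rules.
\begin{itemize}
\item[(R1)] If the windows include a separated pair, the $L^2$ norm of the
expression is at most $X_d(\xi)^{1/2}$ times the $L^\infty$ norms of the other
factors.
\item[(R2)] If they include two disjoint separated pairs, its $L^1$ norm is at
most $X_d(\xi)$ times the $L^\infty$ norms of the other factors. For each pair
made of pieces of $z^\sharp$, one factor $X_d^{1/2}$ may be replaced by
$Y_d^{1/2}$.
\end{itemize}
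Only $O(1)$ windows are near $\xi$. By \eqref{small} and Bernstein's
inequality, each of them satisfies
\begin{equation}\label{sup}
\|z_I\|_\infty^2\lesssim\alpha d .
\end{equation}

\begin{lemma}\label{core}
Let $d\ge\delta$. Consider a cubic or quintic term of $\cN$ with inputs
$z_{I_j}$, multiplied by one further factor $\overline{z_{I}}$, and possibly
modified by the operators above. Suppose that the windows are near $\xi$ and
include two disjoint separated pairs. Then the $L^1$ norm of this expression is
$\lessapprox\kappa^{-1}D_d(\xi)$. It is $\lessapprox D_d(\xi)$ if the further
factor is a piece of $z^\sharp$.
\end{lemma}

\begin{proof}
For $d<d_0$ the derivative and the $L^\infty$ norms are $O(1)$, and (R2)
applies. Let $d\ge d_0$. By \eqref{sup}, a quintic term contributes
$\alpha dX_d\le\kappa dX_d$. A cubic term contributes $dX_d$. This proves the
first claim.

For the second, split each input of the cubic term into $z^\sharp$ and the
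\emph{low} part $S_{\kappa/10}z$. If at most one input is low, one of the two
pairs is made of pieces of $z^\sharp$. We obtain
$d(X_dY_d)^{1/2}\le d(\kappa X_d+\kappa^{-1}Y_d)$.

Suppose that at least two inputs are low. The term
$((1-S)(z_1\bar z_2))\partial_xz_3$ vanishes if $z_1$ and $z_2$ are both low,
and otherwise $z_3$ is low. In $S(z_1\partial_x\bar z_2)z_3$ one of $z_1,z_2$
is low, which forces $|\xi_2|\le3\kappa$. So the derivative always falls on a
frequency $O(\kappa)$, and we obtain $\kappa X_d$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{cut}]
Let $\Gamma=\Pi_\gamma-\Pi_{\gamma'}$. The bound for $\|v\|_\infty$ follows
from $v=\Gamma S_4z$ and \eqref{small}. Between jumps,
$$iv_t+v_{xx}=\cN(v)+R,\qquad R=\Gamma\cN(z)-\cN(\Gamma z).$$
By \eqref{localmass}, $\cN(v)$ gives the term $f_2$ of Definition \ref{packet}.

\smallskip\noindent{\bf The commutator.}
Write $R=\sum_{d\ge\delta/2}R_d$ by applying $\psi_d$ to the input frequencies.
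Suppose that the inputs are farther than $20Ad$ from $\gamma$ and $\gamma'$.
Then the symbol of $\Gamma$ takes the same value, $0$ or $1$, at all the inputs
and at the output, so the symbol of $R_d$ vanishes. Thus all inputs of $R_d$
are within $24Ad$ of $\gamma$, or all are within $24Ad$ of $\gamma'$. In
particular $\|R_{\delta/2}\|_2\lesssim\delta$ by Young's inequality, and we put
$2\Im(\bar vR_{\delta/2})$ into $f_0$.

Let $d\ge\delta$, and abbreviate $D_d=D_d(\gamma)+D_d(\gamma')$. We put
$2S_d\Im(\bar vR_d)$ into $f_0$. Here the frequency of $v$ is within $2d$ of
the output frequency of $R_d$. Decompose all factors into windows. Lemmas
\ref{pairs} and \ref{core} give
\begin{equation}\label{f0}
\|S_d(\bar vR_d)\|_1\lessapprox\kappa^{-1}D_d.
\end{equation}
The factor $\kappa^{-1}$ is absent if $\gamma,\gamma'$ have the same sign,
since then $v=\Gamma z^\sharp$.

The remainder $2(1-S_d)\Im(\bar vR_d)$ vanishes for $d\ge16$. For $d<16$ it is
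the derivative of a function which is $O(d^{-1}k_d*|vR_d|)$, and we put this
function into $f_1$. We claim that
$$\|R_d\|_2^2\lessapprox d^2D_d\qquad(\delta\le d<16).$$
For $d\ge d_0$ this follows from (R1) and \eqref{sup}. For $d<d_0$ it follows
from (R1), because the definition of a barrier improves \eqref{sup} to
$\|z_I\|_\infty^2\lessapprox\alpha d^2$. So we may take
$\pi=\omega_{16}/\|\omega_{16}\|_1$, and for $g$ a logarithmic multiple of
$\sum_{\delta\le d<16}d^{-1}|R_d|$.

\smallskip\noindent{\bf The jumps.}
Move one barrier at a time. Suppose that it moves from $\xi$ by a distance $h$.
Put $r=h+\delta$ and $f=v(t+)-v(t-)$. Then
$|\hat f|\lesssim\frac hr|\hat z|$, and $\hat f$ is supported in
$[\xi-r,\xi+r]\cap\{\frac14\le|\zeta|\le4\}$. Hence
$$\|f\|_2\lessapprox h(\alpha/r)^{1/2},\qquad
\|\hat f\|_1\lessapprox\alpha^{1/2}h.$$
The jump of $|v|^2$ is $\Re(f\bar w)$, where $w=v(t+)+v(t-)$. We split $w$ with
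sharp frequency cutoffs, and begin with frequencies $|\zeta|\ge\frac18$. Those
within $2r$ of $\xi$ contribute $\lessapprox\alpha h$ to
$\int\sgn(x-y)f\bar w$, by Cauchy--Schwarz. The Fourier transform of $\sgn$ is
$O(1/|\zeta|)$, so those at distance $\sim r'\ge2r$ contribute
$$\lessapprox\frac1{r'}\,\|\hat f\|_1\,(r'\cdot\alpha r')^{1/2}
\lessapprox\alpha h.$$
There are $O(L)$ dyadic values of $r'$. Frequencies $|\zeta|<\frac18$ occur
only for barriers of opposite signs, and contribute $O(\|\hat f\|_1)=O(h)$.
This proves both bounds for the cost.

\smallskip\noindent{\bf Momentum and energy.}
At a jump, the quadratic parts of $\cP(v)$ and $\cE(v)$ change by
$O(\frac hr\mu_t([\xi-r,\xi+r]))$, and the other parts by $O(\|\hat f\|_1)$.
Both are $O(h)$.

Between jumps the time derivative of $\cE(v)$ is the derivative of $\cE$ at $v$
in the direction $-iR$. It is a sum of integrals of $R_d$ against one, three or
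five factors $v,\bar v$. The term $d=\delta/2$ is $O(\delta)$. If $d\ge16$, put
all but one of these factors in $L^\infty$ and argue as for \eqref{f0}. If
$\delta\le d<16$, apply the partition $\psi_{d'}$ to all the frequencies, of
which there are at most ten. Only $\max(\delta/2,d/4)\le d'\lesssim1$ occurs,
and all frequencies are within $100Ad'$ of $\gamma$ or of $\gamma'$. The case
$d'=\delta/2$ is again $O(\delta)$. Otherwise Lemma \ref{pairs} and (R2) give
the bound $X_{d'}(\gamma)+X_{d'}(\gamma')\lesssim\kappa^{-1}D_{d'}$. The same
argument applies to $\cP$. Since $\kappa\ge\alpha$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{ramp}]
By \eqref{gauged}, $\frac d{dt}\cA(g)=\sum_{n=4,6,8}\Lambda_n(M_n[g])$, with
multipliers linear in $g$. This is the sum over $d\ge\delta/2$ and $I\in\cI_d$
of
$$\ell_{d,I}(g)=\sum_n\Lambda_n\big(\psi_d\,\varphi_I(\bar\xi)\,M_n[g]\big).$$

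\smallskip\noindent{\bf Cancellation.}
On the support of $\psi_d$, merging three or five frequencies into an output of
$\cN$ leaves a tuple of spread at most $12Ad$. So only terms with $e\le12d$
enter $\ell_{d,I}(g)$, and $\ell_{d,I}(g)$ depends only on the values of $g$
within $20Ad$ of $I$. We claim that
\begin{equation}\label{cancel}
\ell_{d,I}(g)=0\quad\text{if $g$ is constant there, or if $d<d_0$ and $g$ is
affine there.}
\end{equation}
Indeed, let $g(\xi)=c_0+c_1\xi$. The sum $\sum_{e\le8d_0}\psi_e$ equals $1$ on
tuples of spread at most $16Ad_0$. So in both cases $M_n[g]$ agrees on the
support of $\psi_d$ with the multiplier of degree $n$ in
$\frac d{dt}(c_0\|z\|_2^2+c_1\cP(z))$. That derivative is zero for every $z$.
Its multipliers therefore vanish after symmetrization in the odd and in the
even indices. The cutoff $\psi_d\varphi_I(\bar\xi)$ is symmetric, and
\eqref{cancel} follows.

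\smallskip\noindent{\bf Size.}
Let $\frac14\le|\zeta|,|\xi|\le4$, and let $I$ be within $30Ad$ of $\xi$. We
claim that
\begin{equation}\label{size}
|\ell_{d,I}(\Pi_\zeta)|\lessapprox D_d(\xi)\quad(d\ge\delta),\qquad
|\ell_{\delta/2,I}(\Pi_\zeta)|\lesssim\delta.
\end{equation}
When $\zeta<0$ we replace $\Pi_\zeta$ by $\Pi_\zeta-1$, as \eqref{cancel}
allows. The weight then vanishes near the origin. The $e$-th quartic term of
$\cA(\Pi_\zeta)$ has a multiplier of size $1/e$, and its four frequencies are
within $5Ae$ of $\zeta$. Let $d\ge\delta$. There are three kinds of terms.

{\bf Case a):} the derivative of the quadratic part. Lemmas \ref{pairs} and
\ref{core} apply directly, the further factor being a piece of $z^\sharp$.

{\bf Case b):} the linear flow acts on the $e$-th quartic term. Then $e\sim d$.
The multiplier gains the factor
$\sum_j(-1)^j\xi_j^2=\sum_j(-1)^j(\xi_j-\zeta)^2=O(e^2)$. All four factors are
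pieces of $z^\sharp$, so (R2) suffices.

{\bf Case c):} $\cN(z)$ is inserted into the $e$-th quartic term. Suppose first
that $d<100e$. Then $d\lesssim1$, and (R2) leaves at least two factors in
$L^\infty$. By \eqref{sup} we get $e^{-1}\alpha dX_d\lesssim D_d$. Suppose next
that $d\ge100e$. Put two of the three outer factors in $L^\infty$. Their
frequencies lie in an interval of length $O(e)$, so they cancel the factor
$1/e$. The third outer frequency and the inputs of $\cN$ have spread at least
$Ad/2$, and their alternating sum is at most $4Ae\le Ad/25$. So Lemmas
\ref{pairs} and \ref{core} apply as in Case a).

For $d=\delta/2$ the multipliers are $O(1)$ if $n=4$ and $O(1/\delta)$ if
$n=6,8$. They are supported in a cube of side $O(\delta)$, and Young's
inequality gives \eqref{size}.

\smallskip\noindent{\bf Conclusion.}
We must estimate $\sum\ell_{d,I}(g)$ for
$g=\int_\xi^{\xi'}\Pi_\zeta\,d\zeta$. By \eqref{cancel},
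$\ell_{d,I}(\Pi_\zeta)=0$ unless $\zeta$ is within $21Ad$ of $I$. By
\eqref{size}, the scale $\delta/2$ thus contributes $O(\delta(\xi'-\xi))$, and
a scale $d\ge d_0$ contributes $\lessapprox(\xi'-\xi)D_d$. Let
$\delta\le d<d_0$. The weight $g$ is affine away from the
$\delta$-neighbourhoods of $\xi$ and $\xi'$. So only the $O(1)$ windows within
$21Ad$ of these two points contribute. For each of them the relevant $\zeta$
form a set of measure $O(\min(d,\xi'-\xi))$, and \eqref{size} finishes the
proof.
\end{proof}

\section{Construction of the Barriers}\label{barriers}

We prove Proposition \ref{cheap} for positive frequencies. The proof for
negative frequencies is the same. We first check that the quartic correction
does not disturb the monotonicity of the tail mass by much.

\begin{lemma}\label{regular}
Write $H_t(\xi)=\int\Pi_\xi|\hat z|^2+q(\xi)$. Then $|H_t|\lesssim\alpha^2$ on
$[\frac14,4]$. If $\xi,\xi'\in[\frac14,4]$ and $r\ge\max(\delta,|\xi-\xi'|)$,
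then
$$|q(\xi')-q(\xi)|\le\alpha r\mu_t^*(\xi,r),\qquad
|H_t(\xi')-H_t(\xi)|\le3r\mu_t^*(\xi,r).$$
\end{lemma}

\begin{proof}
By Young's inequality, the $e$-th term $q_e$ of $q$ satisfies
$$|q_e(\zeta)|+e|q_e'(\zeta)|\lesssim\mu_t([\zeta-5Ae,\zeta+5Ae])^2.$$
With \eqref{small} this bounds $H_t$. Use the bound for $q_e$ when $e\le r$,
and the bound for $q_e'$ when $e>r$. In both cases
$|q_e(\xi')-q_e(\xi)|\lesssim\alpha^2r\mu_t^*(\xi,r)$, and there are $O(L)$
terms. Finally, the quadratic part of $H_t$ changes by at most
$\mu_t([\xi-2r,\xi+2r])$.
\end{proof}

For $0\le j\le2n_0+1$ let $W_j=[\frac12-\frac j{32n_0},2+\frac j{32n_0}]$. Call
$\xi$ \emph{$(a,d)$-light} at time $t$ if $\mu_t^*(\xi,d)\le a$. Define
$$\Theta(a,W)=\int\sum_{\delta\le d<d_0}\ \sum_Id\,D_d(I)\ dt,$$
where the inner sum runs over the windows $I\in\cI_d$ which contain a point of
$W$ that is $(a,d)$-light at time $t$. Since $D_d(I)\lesssim1$, we have the
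trivial bound
\begin{equation}\label{trivial}
\Theta(a,W_j)\lessapprox\lambda^{K+2}.
\end{equation}
In the next two lemmas $\alpha\le a\le\alpha(20L)^{n_0}$.

\begin{lemma}\label{slide}
Let $j\le2n_0$. There are barriers $\gamma_p$, $p\in W_j$, on the whole time
interval, with $\gamma_p=p+O(\alpha)$ and
\begin{equation}\label{average}
\int_{W_j}\cost(\gamma_p)\,dp\lessapprox\Theta(20a,W_{j+1})+\Phi.
\end{equation}
Moreover, suppose that $d\ge\delta$ and that $\xi\in W_j$ is $(a/L,d)$-light at
time $t$. Then there is $\zeta=O(\alpha)$ such that
\begin{equation}\label{isometry}
|\gamma_p(t)-(p-\zeta)|\le d\qquad\text{for all $p\in W_j$ with }
|p-\zeta-\xi|\le2C_1d.
\end{equation}
\end{lemma}

\begin{proof}
Put $G_t(\xi)=-\int_1^\xi H_t$ and
$$\Psi_t(p)=\max_{1/4\le\xi\le4}\Big(G_t(\xi)-\frac a2\xi^2+ap\xi\Big).$$
Let $x_t(p)$ be the least maximizer. The function $\Psi_t$ is convex, $x_t$ is
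nondecreasing, and $\partial_p\Psi_t=ax_t$ almost everywhere. Since
$|H_t|\lesssim\alpha^2$, the maximizer $x=x_t(p)$ is an interior point, and
\begin{equation}\label{euler}
p=x+H_t(x)/a.
\end{equation}
In particular $x=p+O(\alpha)\in W_{j+1}$.

\smallskip\noindent{\bf Step 1: contact points are light.}
Let $4\delta\le r\le\frac18$. Maximality and Lemma \ref{regular} give
\begin{align*}
ar^2&\ge G_t(x+r)+G_t(x-r)-2G_t(x)=\int_0^r\big(H_t(x-h)-H_t(x+h)\big)\,dh\\
&\ge\frac r2\,\mu_t\big([x-\tfrac r4,x+\tfrac r4]\big)
-2\alpha r^2\mu_t^*(x,\delta).
\end{align*}
Radii larger than $\frac1{32}$ contribute $O(\alpha^2)$ to $\mu_t^*$. Hence
$\mu_t^*(x,\delta)\le8a+16\alpha\mu_t^*(x,\delta)$, and $x$ is
$(10a,\delta)$-light.

Let $d\ge\delta$. By \eqref{euler} and Lemma \ref{regular},
$|x_t(p)-x_t(p')|\le d$ now implies $|p-p'|\le31d$. Therefore
\begin{equation}\label{spreadout}
|\{p\in W_j:x_t(p)\in I\}|\le31d\qquad(I\in\cI_d).
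\end{equation}

\smallskip\noindent{\bf Step 2: variation in time.}
For fixed $p$ the function $\Psi_t(p)$ is Lipschitz in $t$, being a maximum of
uniformly $C^1$ functions. Where it is differentiable, its derivative is
$(\partial_tG_t)(x_t(p))$. Take $p_0<p_1<\cdots$ in $W_j$ and write
$x_k=x_t(p_k)$. For almost every $t$,
$$\sum_k\big|\partial_t\big(\Psi_t(p_{k+1})-\Psi_t(p_k)\big)\big|
=\sum_k\Big|\int_{x_k}^{x_{k+1}}\partial_tH_t\Big|.$$
Apply Lemma \ref{ramp} to each term. The intervals $(x_k,x_{k+1})$ are disjoint
and have light endpoints. For a given $I\in\cI_d$, the sum of
$\min(d,x_{k+1}-x_k)$ over those with an endpoint in $I$ is at most $3d$. So
the right side is $\lessapprox f(t)$, where $f$ is the integrand of
$\Theta(20a,W_{j+1})$ plus $\delta+\sum_{d\ge d_0}D_d$. Note that $f$ does not
depend on the points $p_k$.

Integrate from $t$ to $t'>t$ and take the supremum over all choices of the
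$p_k$. This bounds the total variation in $p$ of $\Psi_{t'}-\Psi_t$. That is,
\begin{equation}\label{variation}
a\int_{W_j}|x_{t'}(p)-x_t(p)|\,dp\lessapprox\int_t^{t'}f.
\end{equation}

\smallskip\noindent{\bf Step 3: the barriers.}
Choose a finite partition $t_0<t_1<\cdots$ of the time interval, so fine that
the measure $\mu_t-\mu_{t_i}$ has norm at most $\alpha^2\delta$ for
$t\in[t_i,t_{i+1}]$. Put $\gamma_p(t)=x_{t_i}(p)$ on $[t_i,t_{i+1})$. This
point stays $(20a,\delta)$-light on $[t_i,t_{i+1}]$, so $\gamma_p$ is a
barrier. The variation in \eqref{average} is bounded by summing
\eqref{variation} over $i$. The rest of the cost is bounded by
\eqref{spreadout}.

For the last claim let $t\in[t_i,t_{i+1})$ and $\zeta=H_{t_i}(\xi)/a$. The
point $\xi$ is $(2a/L,d)$-light at time $t_i$. By \eqref{euler} and Lemma
\ref{regular},
$$|\gamma_p(t)-(p-\zeta)|\le\frac6L\big(|\gamma_p(t)-\xi|+d\big).$$
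This implies \eqref{isometry}, since $L$ is large.
\end{proof}

We now use these barriers to estimate $\Theta$ itself, at a lower threshold.

\begin{lemma}\label{gain}
For $1\le j\le2n_0$ we have
$$\Theta(a/L,W_{j-1})\lessapprox\alpha\big(m+\Phi+\Theta(20a,W_{j+1})\big).$$
\end{lemma}

\begin{proof}
It is enough to treat one scale $\delta\le d<d_0$. In each window
$[kd,(k+1)d)\subset W_j$ choose $p_k$ such that $\nu_k:=\cost(\gamma_{p_k})$ is
at most the average of the cost over that window. Write $\gamma^k$ for
$\gamma_{p_k}$, and put
$$v_k=\big(\Pi_{\gamma^{k-10}}-\Pi_{\gamma^{k+10}}\big)z.$$

Suppose that at time $t$ the window $I$ contains an $(a/L,d)$-light point of
$W_{j-1}$, and let $\zeta$ be as in \eqref{isometry}. Let $I'$ be a window near
$I$, with centre $c'$, and define $k$ by $c'+\zeta\in[kd,(k+1)d)$. Our choice
of $d_0$ ensures that $p_{k\pm10}$ are defined, and \eqref{isometry} gives
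\begin{equation}\label{position}
\gamma^{k\pm10}(t)\in c'\pm[8d,12d].
\end{equation}
Thus $z_{I'}(t)=\varphi_{I'}(D)v_k(t)$. In this way each separated pair in
$D_d(I)$ gives a pair of indices $(k,l)$ with $|k-l|\lesssim1$. We say that
$(k,l)$ is \emph{active} at time $t$. By \eqref{position}, an active pair comes
from only $O(1)$ windows $I$. So the contribution of the scale $d$ to
$\Theta(a/L,W_{j-1})$ is at most a constant times
\begin{equation}\label{active}
\sum_{|k-l|\lesssim1}d\,\sup_h\int_{\{(k,l)\text{ active}\}}
\|v_k\,\tau_hv_l\|_2^2\,dt.
\end{equation}

Fix $(k,l)$, and let $\nu$ be the sum of the costs of the four barriers
involved. Their total variation is at most $\nu/\alpha$. Cut the time interval,
at jump times, into at most $1+\nu/(\alpha d)$ pieces, inside each of which the
four barriers move by at most $d$. Discard the pieces on which $(k,l)$ is never
active.

Consider a remaining piece. By \eqref{position} and Lemma \ref{cut}, $v_k$ and
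$v_l$ are packets on it, with bands of length $28d$ at distance at least $72d$.
By the definition of a barrier, their masses are $\lessapprox\min(m,\alpha d)$.
In particular their squared suprema are much smaller than $d$. Apply Lemma
\ref{bilinear} on each piece and sum. The $(k,l)$ term of \eqref{active} is
$$\lessapprox\Big(1+\frac\nu{\alpha d}\Big)\alpha d\min(m,\alpha d)
+\alpha d\,\nu\lesssim\alpha d\,(m+\nu).$$
There are $O(1/d)$ pairs $(k,l)$, and
$\sum_kd\,\nu_k\le\int_{W_j}\cost(\gamma_p)\,dp$. The lemma follows from
\eqref{average}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{cheap}]
Put $\Theta_i=\Theta(20\alpha(20L)^i,W_{2i+1})$. For $i<n_0$, Lemma \ref{gain}
with $a=\alpha(20L)^{i+1}$ and $j=2i+2$ gives
$$\Theta_i\lessapprox\alpha(m+\Phi+\Theta_{i+1}).$$
By \eqref{trivial} and the choice of $n_0$,
$$\Theta_0\lessapprox\alpha(m+\Phi)+\alpha^{n_0}\lambda^{K+2}
\lesssim\alpha m+\Phi.$$
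Now apply Lemma \ref{slide} with $a=\alpha$ and $j=0$. By \eqref{average}, some
$p$ in the middle third of the given interval yields the required barrier.
\end{proof}

\section{Proofs of Proposition \ref{global} and Theorem \ref{exist}}

We return to the original units and let the dyadic scale $\lambda\ge N$ vary.
Each scale has its own gauge, in which now $S=S_{\kappa\lambda}$. Define
$$\nu_\lambda=\lambda^{-K}+L^{C_2}\Big(\alpha m+\sum_{d\ge d_0}\int D_d\,dt\Big),
\qquad
y_\lambda=\nu_\lambda+\int_{\lambda/4\le|\xi|\le4\lambda}|\hat u_0|^2.$$
The bracket is the number computed in the previous sections at the scale
$\lambda$, and $C_2$ is a large constant. Proposition \ref{cheap} and Lemma
\ref{cut} provide packets on $[0,T]$, whose barriers may be placed in any
prescribed intervals of length $\gtrsim\lambda$ in
$\{\lambda/2\le|\xi|\le2\lambda\}$. They are of two kinds.
\begin{itemize}
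\item A \emph{high packet} has barriers of the same sign. Its cost is
$O(\nu_\lambda)$. Its mass is $O(\lambda^{-2\sigma})$ by \eqref{small}. Its
mass is also $O(y_\lambda)$, by \eqref{convert} at time $0$ and the bound on
the cost.
\item A \emph{low packet} has barriers of opposite signs. Its cost is
$O(\lambda^\sigma\nu_\lambda)$, and its mass is at most $M$. Its momentum $\cP$
and energy $\cE$ vary by $O(\lambda^{1+\sigma}\nu_\lambda)$ and
$O(\lambda^{2+\sigma}\nu_\lambda)$ respectively.
\end{itemize}
Both kinds satisfy $\|v\|_\infty^2\lessapprox\lambda^{1-\sigma}$.

It remains to bound $\nu_\lambda$. A \emph{$\lambda$-bump} is a bounded symbol,
smooth at scale $\lambda$, which is supported in an interval contained in
$\{\frac35\lambda\le|\xi|\le\frac85\lambda\}$. Write
$\bar y_r=\sum_{\lambda\sim r}y_\lambda$.

\begin{lemma}\label{coarse}
\begin{itemize}
\item[(i)] If $\varphi$ is a $\lambda$-bump, then
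$\sup_t\|\varphi(D)u\|_2^2\lesssim y_\lambda$.
\item[(ii)] Let $\varphi_j$ be $\lambda_j$-bumps, where
$N\le\lambda_2\le\lambda_1\le\lambda_2^3$, on intervals at distance
$\gtrsim\lambda_1$. Then
$$\lambda_1\cB\big(\varphi_1(D)u,\varphi_2(D)u\big)\lesssim
\lambda_2^{-2\sigma}y_{\lambda_1}+\lambda_1^{-2\sigma}y_{\lambda_2}.$$
\item[(iii)] Let $r\ge N^{3/2}$. Let $\varphi_1,\varphi_2$ be bounded, smooth
at scale $r$, and supported in intervals of $\{|\xi|\lesssim r\}$ at distance
$\gtrsim r$. Then $r\,\cB(\varphi_1(D)u,\varphi_2(D)u)\lesssim\bar y_r$.
\end{itemize}
\end{lemma}

\begin{proof}
Given a $\lambda$-bump $\varphi$, choose a high packet $v$ whose barriers lie
on either side of its interval, at distance comparable to a small multiple of
$\lambda$. By \eqref{convert}, $\varphi(D)u=\varphi(D)(e^{-i\theta}v)$ up to a
negligible error. The main term is $O(k_\lambda*|v|)$. Negligible errors are
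harmless, because $y_\lambda\ge\lambda^{-K}$, and $T$ and all the scales
involved are bounded by a power of the smallest scale. This gives (i), and (ii)
follows from Lemma \ref{bilinear}.

In (iii), one of the intervals, say the first, is at distance $\gtrsim r$ from
the origin. So we may assume that $\varphi_1$ is a $\lambda_1$-bump with
$\lambda_1\sim r$. Split $\varphi_2$ into $O(1)$ bumps, to which (ii) applies,
and a piece supported in $|\xi|\le\lambda_1/10$. The last piece is dominated as
above by a low packet at the scale $\lambda_1/8$. By Lemma \ref{bilinear} it
contributes $O(y_{\lambda_1}+\lambda_1^{-\sigma}\nu_{\lambda_1/8})$.
\end{proof}

\begin{lemma}\label{close}
Under \eqref{hyp}, for every dyadic $\lambda\ge N$,
$$\nu_\lambda\lesssim(N^4/\lambda)^K
+\lambda^{-2s-\sigma/(2K)}\|u_0\|_{\dot H^s}^2.$$
\end{lemma}

\begin{proof}
Put
$$w_\lambda=(N^4/\lambda)^K+\lambda^{-2s}\|u_0\|_{\dot H^s}^2,\qquad
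Z=\sup_{\lambda\ge N}y_\lambda/w_\lambda.$$
The number $Z$ is finite. Indeed $u$, and hence $z$, is bounded in every $H^k$
uniformly in $\lambda$, so $y_\lambda-\lambda^{-K}$ decays faster than any
power. Note that $w_{\lambda d}\lesssim d^{-2\sigma}w_\lambda$ for $d\gtrsim1$,
and $w_{\lambda d}\le d^{-K}w_\lambda$ for $d\le1$. We claim that
\begin{equation}\label{recursion}
\nu_\lambda\le C(N^4/\lambda)^K+\kappa^{1/2}Zw_\lambda.
\end{equation}
This gives $Z\le C+Z/2$, and then the lemma, since
$\kappa=\lambda^{-\sigma/K}$.

Fix $\lambda$ and $d\ge d_0$, and put $r=\lambda d$. Let
$\mathcal X_d=d\int X_d\,dt$ and $\mathcal Y_d=d\int Y_d\,dt$, computed in the
rescaled units. In the original units, $\mathcal X_d$ is bounded by $O(1)$
terms $r\cB(z_I,z_J)$, where $I,J$ are separated windows of length $r$ in
$\{|\xi|\lesssim r\}$. The same holds for $\mathcal Y_d$ with $z^\sharp$ in
place of $z$. By \eqref{convert} we may replace $z_I$ by
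$\varphi_I(D)(e^{i\theta}u_I)$. Here $u_I=\tilde\varphi_I(D)u$, with
$\tilde\varphi_I$ a bump supported in $5I$. So Lemma \ref{coarse}(iii) gives
\begin{equation}\label{XY}
\mathcal X_d+\mathcal Y_d\lesssim\bar y_r\lesssim d^{-2\sigma}Zw_\lambda
\qquad\text{if }r\ge N^{3/2}.
\end{equation}
Hence the scales $d>\lambda$ contribute
$\lessapprox\kappa^{-1}\alpha Zw_\lambda\le\kappa Zw_\lambda$ to $\nu_\lambda$.
For the remaining terms we distinguish two cases.

{\bf Case a):} $\lambda\le N^2$. The trivial bound $X_d+Y_d\lesssim d$ shows
that they are $O(T\lambda^6)$. We have
$T\lambda^6\le N^{2K}\le(N^4/\lambda)^K$.

{\bf Case b):} $\lambda>N^2$. Now \eqref{XY} holds for all $d\ge d_0$, so
$\sum_dd^\sigma\kappa\mathcal X_d\lesssim\kappa Zw_\lambda$. By \eqref{convert}
and Lemma \ref{coarse}(i), $\alpha m\lesssim\alpha Zw_\lambda$. It remains to
improve the bound for $\mathcal Y_d$ when $d\le\lambda$.

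Let $I$ be the window of the pair which is farther from the origin. Then $u_I$
is a sum of $O(1)$ bumps at scales $\sim r$. Put $\varrho=\kappa\lambda/100$,
so that $z^\sharp=(1-S_{10\varrho})z$. Split $u_J$ into $S_\varrho u_J$ and
$O(L)$ bumps at scales $\varrho\lesssim\lambda_2\lesssim r$. In
$(1-S_{10\varrho})(e^{i\theta}S_\varrho u_J)$ we may replace $e^{i\theta}$ by
$(1-S_\varrho)e^{i\theta}$. By \eqref{small}, this function is
$O(\|\theta_x\|_\infty/\varrho)=O(\alpha)$. Parts (iii) and (ii) of Lemma
\ref{coarse} now give
$$\mathcal Y_d\lessapprox\alpha^2\bar y_r
+\sum_{\varrho\lesssim\lambda_2\lesssim r}
\big(\lambda_2^{-2\sigma}\bar y_r+r^{-2\sigma}y_{\lambda_2}\big)
\lessapprox\alpha^2\kappa^{-K}d^{-2\sigma}Zw_\lambda.$$
Since $\kappa^K=\alpha$, we obtain
$\sum_{d\le\lambda}d^\sigma\kappa^{-1}\mathcal Y_d\lessapprox\kappa Zw_\lambda$.
This proves \eqref{recursion} for large $N$.
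\end{proof}

\begin{proof}[Proof of Proposition \ref{global}]
The hypotheses imply \eqref{hyp}. Take $\lambda=N^8$. Since $K\ge C_0\ge8s$,
Lemmas \ref{coarse}(i) and \ref{close} give
\begin{equation}\label{high}
\nu_\lambda+\sup_t\int_{|\xi|\ge\lambda/8}|\xi|^{2s}|\hat u|^2\,d\xi
\lesssim N^{-2C_0}.
\end{equation}

For the low frequencies we use the norm
$\|f\|_\flat=\|\min(|\xi|,1)\hat f\|_2$. Suppose that $\|f\|_2^2\le M$.
Splitting $f$ at frequency $1$ shows that
$\|\partial_x\theta[f]\|_\infty\lesssim\lambda\|f\|_\flat$, and then that
\begin{equation}\label{flat}
\|e^{\pm i\theta[f]}f\|_\flat\lesssim\lambda\|f\|_\flat.
\end{equation}
By interpolation, $\|u_0\|_\flat\lesssim\eta:=N^{-C_0\min(1,1/s)}$.

Let $v$ be a low packet at the scale $\lambda$. By \eqref{flat},
$\|v_x(0)\|_2\lesssim\lambda^2\eta$. Lemma \ref{coercive} and the
Gagliardo--Nirenberg inequality give
$$\|v_x\|_2^2\sim|\cE(v)|+\cP(v)^2.$$
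This is the only place in the proof where $M<M^*(b)$ is used. By \eqref{high},
$\cE(v)$ varies by $O(\lambda^3\eta^2)$ and $\cP(v)$ by $O(\lambda^2\eta^2)$.
Hence $\|v_x(t)\|_2\lesssim\lambda^2\eta$ on $[0,T]$. Also
$\|z-v\|_2\lesssim\eta$, by \eqref{high} and \eqref{convert}. A second use of
\eqref{flat} gives $\|u(t)\|_\flat\lesssim\lambda^3\eta$. Therefore
$$\|S_\lambda u(t)\|_{\dot H^s}\lesssim\lambda^s\|u(t)\|_\flat^{\min(s,1)}
\lesssim\begin{cases}N^{(32-C_0)s},&s\le1,\\N^{8(s+3)-C_0/s},&s>1.\end{cases}$$
Both exponents are negative. With \eqref{high}, this proves the proposition for
large $N$, and hence Theorem \ref{main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exist}]
We may assume that $\|u_0^n\|_2^2\le M<M^*(b)$ for all $n$. By time reversal
and a diagonal argument, it suffices to work on one interval $[0,T]$. Take
$K>2C_0/s$. After a rescaling which does not depend on $n$, all the solutions
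$u^n$ satisfy the hypotheses of Proposition \ref{global} with the same $N$. The
data converge in $H^s$, so Lemma \ref{close} gives
\begin{equation}\label{tail}
\lim_{\lambda_0\to\infty}\ \sup_n\sum_{\lambda\ge\lambda_0}
\lambda^{2s}y_\lambda(u^n)=0.
\end{equation}
By Lemma \ref{coarse}(i), the high frequencies of $u^n(t)$ are small in $H^s$,
uniformly in $n$ and $t$. The estimates below are also uniform, and we drop the
index $n$.

Next we show that no mass escapes to spatial infinity. Let $v$ be a low packet
at a large scale $\lambda$. Test its balance law against $1-\chi(x/R)$. This
shows that $\int(1-\chi(x/R))|v|^2$ varies by at most
$C\lambda^\sigma\nu_\lambda+C_{\lambda,T}/R$. As $\lambda\to\infty$, both
$\lambda^\sigma\nu_\lambda$ and $\||u|-|v|\|_2\le\|z-v\|_2$ tend to zero. So
the functions $u^n(t)$ are uniformly small in $L^2(|x|>R)$ for large $R$. With
\eqref{tail}, it follows that they form a precompact subset of $H^s$.

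Finally let $\hat\phi\in C_c^\infty$. We may assume that $\phi$ is real. It is
then a packet of cost zero, constant in time. For large dyadic $\lambda$, the
difference $\mathcal F(S_{2\lambda}u)-\mathcal F(S_\lambda u)$ is a sum of
products with all frequencies at most $4\lambda$ and one at least $\lambda$.
Multiply by $\phi$, integrate, and cut each factor into windows of length
$2^{-10}\lambda$. Lemma \ref{pairs} provides two disjoint pairs of factors at
frequency distance $\gtrsim\lambda$. The product of each pair has squared
$L^2_{t,x}$ norm $O(\bar y_\lambda/\lambda)$. This follows from Lemma
\ref{coarse}(iii), or, for a pair containing $\phi$, from Lemma \ref{bilinear}
applied to $\phi$ and a high packet. The derivative, or the two remaining
factors, cost $O(\lambda)$. Summing over the scales, we get
$$\sup_{t\le T}\Big|\int_0^t\!\!\int
\big(\mathcal F(u)-\mathcal F(S_\lambda u)\big)\phi\Big|
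\lesssim_\phi\lambda^{-2s}.$$
For fixed $\lambda$, the map $u\mapsto\int\mathcal F(S_\lambda u)\phi$ is
continuous on $L^2$ and bounded on bounded sets. So the functions
$t\mapsto\int u^n(t)\phi$ are equicontinuous. By the Arzel\`a--Ascoli theorem a
subsequence of $u^n$ converges in $C([0,T];H^s)$. The last display lets us pass
to the limit in the equation. Conservation of mass and \eqref{bound} pass to
the limit as well.
\end{proof}

\end{document}
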